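\documentclass[12pt,reqno]{article}

\title{Infinite Planar Triangulations with Bounded Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\s}{{\mathbf s}}
\newcommand{\kk}{{\mathbf k}}
\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\note}{{\noindent \bf Note.\ }}

\begin{document}
\maketitle

\begin{abstract}
For every $M\ge7$, the uniform measure on rooted triangulations of the sphere
with $n$ vertices and all degrees at most $M$ is shown to converge weakly as
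$n\to\infty$. Loops and multiple edges are allowed. The limit is a random
triangulation of the plane, and it still exists when the degrees are given
arbitrary positive weights. For this class of triangulations, this proves a
conjecture of Benjamini and Schramm.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

What does a typical planar geometry of bounded curvature look like?

Without the bound the answer is known. Angel and Schramm \cite{AS} proved that
a uniform triangulation of the sphere, seen from its root, converges to a
random triangulation of the plane. The curvature at a vertex is proportional
to $6$ minus its degree, so bounding the curvature means bounding the degrees
by some $M$. Benjamini and Schramm \cite{BS} showed that every subsequential
limit is then recurrent, and conjectured that the limit exists for every
$M\ge6$. The conjecture is restated in \cite{AS}. The case $M=6$ is
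degenerate: at most twelve vertices are curved, and the limit is the
triangular lattice \cite{BS}. We know of no published proof for any finite
$M\ge7$.

Local limits have since been found for many classes of planar maps, among them
quadrangulations \cite{Kri}, Boltzmann maps \cite{Ste}, triangulations with an
Ising model \cite{AMS} and regular bipartite maps \cite{Tok}. These results
rest on exact enumeration or on a bijection with trees. No explicit formula or
bijection is known when all faces are triangles and the vertex degrees are
bounded as well. The bound is an interaction between the triangles around a
vertex, and for small $M$ it is a strong one. A priori several phases could
coexist, and the uniform measure could oscillate between them.

Physicists know such models as dually weighted graphs, or as lattice gravity
with a higher curvature term. Kazakov, Staudacher and Wynter \cite{KSW1,KSW2}
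studied them by character expansions, and found no transition to a flat phase
in a solvable family. Simulations of triangulations with few allowed degrees
also point to a single phase \cite{BCT}.

\medskip

Our approach is to regard a triangulation as a rational function with three
critical values, and to give it a fourth one which is free to move. The
resulting functions form a compact Riemann surface, on which a meromorphic
function has as many zeros as poles. This way of producing recursions goes
back to Kontsevich and Manin \cite{KM}. Relations of this kind for branched
covers were found by Zvonkine \cite{Zvo}, and Rossi \cite{Ros} connected covers
with bounded ramification to the WDVV equations. Such relations only see the
degrees of vertices. To see how the vertices are arranged, we apply the
argument principle on a part of the surface which has a boundary, and solve the
resulting equation by a Wiener--Hopf factorization.

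Several other ideas are borrowed. The Laurent series that we factor appears in
\cite{KSW1}. Budd \cite{Bud} used Wiener--Hopf factorization for Boltzmann
maps. Identifying a local limit through the equations it must satisfy is the
strategy of Budzinski and Louf \cite{BL}. The pattern and ratio arguments are
adapted from Kesten \cite{Kes}.

Section~\ref{sec:basic} develops a local surgery, and Section~\ref{sec:count}
derives the counting identities. Section~\ref{sec:deg} shows that the degree
frequencies converge. Section~\ref{sec:local} treats triangulations with a
hole, and the limit is taken in Section~\ref{sec:limit}.

\subsection{Definitions}

A {\em triangulation} is a planar map all of whose faces have degree $3$.
Loops and multiple edges are allowed, so these are the type I triangulations
of \cite{AS}. The {\em size} is the number of vertices. A {\em dart} is an
oriented edge, the degree of a vertex is the number of darts leaving it, and a
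root is a dart. A triangulation of size $n$ has $6n-12$ darts.

Throughout, fix $M\ge7$ and positive numbers $t_1,\dots,t_M$, and put $t_k=0$
for $k>M$. The {\em weight} of a triangulation is $\prod_v t_{\deg v}$. Only
triangulations of positive weight are considered. Let $\tau_n$ be the
probability measure on rooted triangulations of size $n$ which is proportional
to the weight, and let $\E_n$ be its expectation. When all $t_k$ equal $1$,
this is the uniform measure conditioned on degrees at most $M$. Weak
convergence means convergence of the law of every ball around the root.

A {\em patch} is a triangulated polygon whose boundary is a simple cycle,
possibly of length $1$ or $2$. The {\em angle} at a boundary vertex is the
number of corners of triangles there. A {\em copy} of a patch in $T$ is an
embedded one. A {\em local count} is a sum, over all darts, of a fixed function
of a neighborhood of bounded radius.

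Constants $c,C$ are positive and never depend on $n$. We write $X\lesssim Y$
for $X\le CY$. For a quantity depending on $n$ and on a cutoff $L$, the
notation $o_L(1)$ means that it tends to $0$ when $n\to\infty$ and then
$L\to\infty$.

\subsection{Main Results}

\begin{thm}\label{thm:main}
For every $M\ge7$ and all positive $t_1,\dots,t_M$, the measures $\tau_n$
converge weakly to a probability measure $\tau$. A sample of $\tau$ is a.s.\
one ended, and so is a triangulation of the plane.
\end{thm}

On the way we obtain a law of large numbers.

\begin{thm}\label{thm:lln}
For each $k\le M$, the proportion of vertices of degree $k$ under $\tau_n$
converges in probability to a positive constant.
\end{thm}

Limits of uniformly rooted finite planar graphs with bounded degrees are
recurrent \cite[Theorem 1.1]{BS}. Rooting at a dart changes the law by a
bounded density, so we get:

\begin{coro}
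A sample of $\tau$ is a.s.\ recurrent.
\end{coro}

\note The conjecture is stated in \cite{AS} for triangulations without loops
(type II) and for simple ones (type III). These classes are not preserved when
a critical value moves, and our proof does not cover them. Within type I there
is no condition on $M\ge7$ or on the positive weights.

\section{Basic Properties}\label{sec:basic}

Let $a_n$ be the total weight of unrooted triangulations of size $n$. Here and
below an object is counted with a factor $1/|\mathrm{Aut}|$. There are at most
exponentially many triangulations \cite{Tut}, and the tubes constructed below
give one of each size $n\ge3$. Multiplying all $t_k$ by a constant does not
change $\tau_n$, so we may assume that $\limsup a_n^{1/n}=1$.

\subsection{Surgery}

Let $(j_1,\dots,j_m)$ be a cyclic sequence of $2$'s and $3$'s in which no $2$
is followed by a $2$. Put a triangle inside each side of an $m$-gon, and one
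more triangle at each vertex with $j_i=3$. This gives an annulus, which we call
a {\em ring}. Its outer angles are the $j_i$. Its inner boundary has one edge
for each $3$, and has angles at most $4$. If all $j_i=3$ the ring is {\em
flat}, and its inner angles are $3$ too.

Alternate flat rings with rings having a single $2$, used in either direction.
For any $m,m'\ge1$ this gives a {\em tube}: an annulus with boundary lengths
$m$ and $m'$, boundary angles $3$, and internal degrees at most $7$. Removing
three disjoint faces from an icosahedron gives a pair of pants with boundary
angles $4$.

Call a patch {\em admissible} if its boundary angles are at most $4$ and its
internal degrees at most $M$. An example is the patch $W_k$ made of $k\le M$
triangles around a vertex. Let $P_0$ and $P_1$ be $W_1$ surrounded by one and
two flat rings respectively. Both are admissible, with a boundary loop of angle
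$3$. The internal degrees are $1,5$ in $P_0$ and $1,5,6$ in $P_1$.

\begin{lemma}\label{lem:surgery}
Let $P$ be admissible. Every triangulation of large size $n$ contains $cn$
disjoint sets of at most $C$ triangles, each of which can be replaced by at
most $C$ triangles containing a copy of $P$. Any subset of these replacements
can be made simultaneously, and no degree then exceeds $M$.
\end{lemma}

\begin{proof}
For a set $D$ of triangles, let $\partial D$ be the set of their sides that
lead out of $D$. By the planar separator theorem \cite{LT}, the $2n-4$
triangles can be partitioned into classes of bounded size with
$\sum|\partial D|\le(2n-4)/8$. Hence $cn$ classes have $|\partial D|<|D|/4$.
In each of them take a subset minimizing $|\partial D|-|D|/4$, which is not
empty, and let $D$ be one of its edge-connected components. Glued along their
common edges, the triangles of $D$ form a sphere with holes.

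No triangle of $D$ has two sides in $\partial D$, since removing it would
improve the minimum. So all boundary angles are at least $2$. If two
consecutive angles were $2$, consider the triangles on the three boundary edges
involved. If they are distinct, removing them reduces $|\partial D|$ by at
least $1$ and $|D|$ by $3$. If not, they make up all of $D$, and removing them
reduces both quantities by the same amount. Either way the minimum improves.

So along each boundary cycle, with angles $j_i$, we can lay a ring with outer
angles $\min(j_i,3)$. Connect these rings to each other and to $P$ by tubes and
pairs of pants, so as to form a sphere with the same holes as $D$. No angle on
$\partial D$ has increased, and the new degrees are at most $M$.
\end{proof}

This is the only place where $M\ge7$ is used.

\subsection{Patterns and Ratios}

\begin{lemma}\label{lem:pattern}
We have $a_n^{1/n}\to1$. For admissible $P$, the $\tau_n$-probability of having
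fewer than $cn$ copies of $P$ is exponentially small.
\end{lemma}

\begin{proof}
Let $\beta_n$ be the weight of triangulations of size $n$ with fewer than
$\ep n$ copies. In each, make $\ep n$ of the $cn$ possible replacements. The
size changes by at most $C\ep n$ and the weight by a factor at most
$C^{\ep n}$. The result has at most $C\ep n$ copies of $P$. It therefore arises
in at most $C^{\ep n}$ ways, since each replaced region is determined up to
boundedly many choices by a copy it contains. Thus
$\beta_n(c/\ep)^{\ep n}\le C^{\ep n}e^{o(n)}$, and for small $\ep$ we get
$\beta_n\le e^{-cn}$.

Let $g_n$ be the weight of triangulations with an ordered pair of distinct
copies of $P_0$. Then $a_n-e^{-cn}\le g_n\lesssim n^2a_n$. Given two such
triangulations, remove $W_1$ from one copy in each, and glue the two loops. The
gluing loop can be recovered from the two sizes, so $g_{n+m-3}\ge cg_ng_m$. By
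Fekete's lemma $g_n^{1/n}$ converges, and the limit must be $1$.
\end{proof}

\begin{lemma}\label{lem:ratio}
We have $a_{n+1}/a_n\to1$. If $F$ is a vector of local counts and $g$ is
continuous, then $\E_{n+1}g(F/n)-\E_ng(F/n)\to0$.
\end{lemma}

\begin{proof}
Let $X_i$ count the copies of $P_i$, and let $r=t_6X_0/X_1$. Replacing $P_0$ by
$P_1$ is a bijection from size $n$ with a marked copy of $P_0$ to size $n+1$
with a marked copy of $P_1$. It multiplies the weight by $t_6$ and changes
local counts by $O(1)$. So it is enough to show that $r\to1$ in probability.

Let $A_0$ be the set of triangulations of size $n$ with $X_0,X_1\ge cn$ and
$r\ge1+\ep$. Let $A_j$ be the set obtained from it by $j$ replacements. For
some $\delta>0$ and all $j\le\delta n$ we have $r\ge1+\ep/2$ on $A_j$. By double
counting, the weight of $A_{j+1}$ is then at least $1+\ep/3$ times that of
$A_j$. Since $a_m=e^{o(m)}$, the weight of $A_0$ is exponentially small. The
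case $r\le1-\ep$ is the same with the inverse replacement.
\end{proof}

\section{Counting}\label{sec:count}

\subsection{Dessins}

A {\em dessin} is a nonconstant rational function $f$ with critical values in
$\{0,1,\infty\}$, up to M\"obius changes of the variable. See \cite{LZ} for
background. The points over $0$, $1$ and $\infty$ are its vertices, edges and
faces, and the degree of a point is the local degree of $f$. The darts are the
lifts of the segment $(0,1)$, and monodromy permutes them. Triangulations are
the dessins whose edges have degree $2$ and whose faces have degree $3$. Local
counts extend to dessins, and to any triple of permutations. Multiplying one
permutation by a transposition changes a local count by $O(1)$.

A point of degree $k$ over $p$ has {\em type} $\alpha=(p,k)$, and we write
$\alpha+q=(p,k+q)$. Put $t_{0,k}=t_k$ and $t_{1,2}=t_{\infty,3}=1$, and let all
other $t_{p,k}$ vanish. Let $Q_0=M$, $Q_1=2$, $Q_\infty=3$. A type is {\em low}
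if $k\le Q_p$, and {\em high} otherwise. Four types get names:
\[
e=(1,2),\qquad \iota=(1,1),\qquad \ell=(0,1),\qquad \omega=(0,M+1).
\]
The first three are an edge, a half-edge and a leaf.

For a list $\s$ of types, let $a_n(\s)$ be the total weight of dessins with $n$
vertices and distinct marked points of these types. The weight is the product
of $t_{p,k}$ over the {\em unmarked} points.

\begin{lemma}\label{lem:low}
There are local counts $Y_\gamma$, one for each low type, such that for every
list $\s$ of low types and $n\ge3$,
\[
a_n(\s)=a_n\Bigl(\E_n\prod_{\gamma\in\s}Y_\gamma+O(n^{|\s|-1})\Bigr).
\]
The same holds if both sides are weighted by $F/n$ for a local count $F$.
Except with exponentially small probability, all $Y_\gamma$ are at least $cn$.
\end{lemma}

\begin{proof}
Let $Y_{(0,k)}$ be $1/t_k$ times the number of vertices of degree $k$, and let
$Y_e=3n-6$ and $Y_{(\infty,3)}=2n-4$. An isolated face of degree $2$ arises in
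a unique way from a triangulation by doubling an edge. An isolated face of
degree $1$, or half-edge, arises by doubling an edge and drawing a loop, or a
half-edge, in a corner of the new face. For these three types let $Y_\gamma$ be
the sum, over all places where this can be done, of the factor by which the
weight changes. This accounts for the dessins whose marks are far apart.

Any dessin with low marks can be {\em repaired}. Delete the half-edges, and as
long as there is a face of degree $1$ or $2$, delete one of its edges. Each
such deletion reduces the sum of $3-\deg$ over the faces. After $O(1)$ steps,
all near the marks, we have a triangulation on the same vertices. So the
dessins with two marks close together have weight $O(n^{|\s|-1}a_n)$.

For the lower bound apply Lemma~\ref{lem:pattern} to $W_k$ and $P_0$. All three
insertions are possible at the edge between the internal vertices of $P_0$.
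\end{proof}

\subsection{A Moving Critical Point}

Fix $n$ and a list of types. Let $H$ be the set of marked rational functions
with $n$ vertices and positive weight, which have exactly one critical point
$b$ outside $f^{-1}\{0,1,\infty\}$, this point being simple. The critical value
$\xi=f(b)$ makes $H$ a finite covering of $\C\setminus\{0,1\}$. So $H$ is a
compact Riemann surface, possibly disconnected, with finitely many {\em cusps}
removed. The weight is constant on each component. Sheets, zeros and poles will
always be counted with this weight.

Let $\xi$ tend to $p\in\{0,1,\infty\}$, and let $\delta$ be its distance to
$p$. The transposition at $\xi$ either joins two cycles of the monodromy at $p$
or splits one. The two degenerations are classical \cite{HM}, and are as
follows. The local models are written in a local coordinate at $p$, up to a
constant factor.

\begin{itemize}
\item {\em Join.} Two points of degrees $k$ and $q$ collide with $b$, at mutual
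distances of order $\delta^{1/(k+q)}$. The local model is $z^k(1-z/y)^q$. The
limit is a dessin with a point of degree $k+q$, and each such dessin accounts
for $k+q$ sheets.

\item {\em Split.} A point of degree $j+j'$ lies with $b$ in a neck which is
pinched. The local model is $z^{j+j'}/(1-z/y)^{j'}$. The limit is a pair of
dessins with distinguished points of degrees $j$ and $j'$, and each pair
accounts for $jj'$ sheets. Seen from the first dessin, the point and $b$ lie at
scale $\delta^{1/j}$, and the second dessin at scale $\delta^{1/j+1/j'}$.
\end{itemize}

Some marks will play no active role. We call them {\em spectators}, denote
their list by $\s$, and suppress it in the notation
\[
\br{A}=a_{n'}(A,\s),\qquad
\br{A\mid B}=\sum_{\s_1\sqcup\s_2=\s}\ \sum_{n_1+n_2=n'}
a_{n_1}(A,\s_1)\,a_{n_2}(B,\s_2).
\]
Here $n'=n-1$ after a join of vertices, $n'=n+1$ after a split of a vertex, and
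$n'=n$ otherwise. A sum over $\gamma,\gamma'$ runs over pairs $\gamma=(p,j)$,
$\gamma'=(p,j')$ with the same $p$, and $t_{\gamma\gamma'}=t_{p,j+j'}$. Only
low types contribute to such a sum.

\begin{prop}\label{prop:two}
For $\alpha=(p,k)$ and $\alpha'=(p',k')$,
\begin{multline}\label{eq:two}
\sum_q t_{p,q}\frac{k+q}{k}\br{\alpha+q,\alpha'}
+\sum_{q<k}\frac{k-q}{k}\,q\,\br{(p,q)\mid\alpha-q,\alpha'}\\
-\sum_q t_{p',q}\br{\alpha,\alpha'+q}
-\sum_{q<k'}q\,\br{(p',q)\mid\alpha,\alpha'-q}\\
=\sum_{\gamma,\gamma'}t_{\gamma\gamma'}\,j'\,
\br{\alpha,\gamma\mid\alpha',\gamma'}+R .
\end{multline}
The remainder $R$ is a combination, with bounded coefficients, of terms in
which two marks join and terms in which a spectator splits. Call this identity
$I(\alpha,\alpha')$. In $I(\alpha,\alpha')+I(\alpha',\alpha)$ the joins in $R$
have nonpositive coefficients.
\end{prop}

\begin{proof}
Let $x,x'$ be the marks of types $\alpha,\alpha'$. Choose the coordinate with
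$x=0$, $x'=\infty$ and $b=1$. In a fixed local coordinate at $p$ we have
$f=\chi z^k+\cdots$, which defines a holomorphic function $\chi=\chi(x,x')$ on
$H$ with no zeros.

If $b$ collides with $x$, by a join or a split, the local model shows that
$|\chi|$ is of order $\delta$. Otherwise use a coordinate in which $x=0$,
$x'=\infty$, and the limit dessin containing $x$ is not degenerate. Then
$|\chi|$ is of order $|b|^k$. If $b$ and $x'$ tend to the same point of that
dessin, of degree $j$, this is of order $\delta^{-k/j}$. In all other cases it
is of order $1$.

So $\chi$ is meromorphic at the cusps, and the sum of its orders is zero.
Multiplying each exponent by its number of sheets and dividing by $k$ gives
\eqref{eq:two}. A join of $x$ with a spectator of degree $q$ puts $(k+q)/k$ on
the left of $I(\alpha,\alpha')$, and $-1$ on the left of $I(\alpha',\alpha)$. A
join of $x$ with $x'$ puts a positive term on the left of both.
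\end{proof}

\begin{prop}\label{prop:four}
The cross-ratio of four marks, of types $\alpha_1,\dots,\alpha_4$, is a
meromorphic function on the compactification of $H$, of degree
\[
\sum_{\gamma,\gamma'}t_{\gamma\gamma'}(j+j')\,
\br{\alpha_1,\alpha_2,\gamma\mid\alpha_3,\alpha_4,\gamma'}+R' .
\]
Here $R'$ is a bounded combination of terms in which two marks join or a mark
splits. The degree does not depend on the order of the four marks.
\end{prop}

\begin{proof}
Count the zeros of the version of the cross-ratio which vanishes when the first
two marks are separated from the last two. A split of an unmarked point gives
$jj'$ sheets with exponent $1/j+1/j'$. The versions differ by M\"obius maps.
\end{proof}

\section{Degree Frequencies}\label{sec:deg}

\subsection{Large Necks}

By convention put $a_1=a_2=1$. For $n_1+n_2=n$ define
\[
\pi_n=\pi_n(n_1,n_2)=\frac{n_1^2n_2^2\,a_{n_1}a_{n_2}}{n^2a_n},\qquad
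S_n=\sum_{n_1+n_2=n}\pi_n .
\]
By Lemma~\ref{lem:ratio}, $S_n\ge c$, and $S_{n+1}$ is comparable to $S_n$.

Let $v$ be the vector with coordinates $v_\gamma=\max(Y_\gamma/n,c)$, indexed by
the low types. It takes values in a box $\mathcal V=[c,C]^d$, and by
Lemma~\ref{lem:low} the truncation at $c$ is rarely active. In sums over
$n_1,n_2$, the vectors $v$ and $v'$ belong to independent samples of
$\tau_{n_1}$ and $\tau_{n_2}$.

The first step is that two large pieces on either side of a neck look alike.

\begin{lemma}\label{lem:sos}
$\displaystyle\sum_{n_1,n_2>L}\pi_n\,\E|v-v'|\lesssim L^{-1/2}S_n$.
\end{lemma}

\begin{proof}
Let $\alpha=(p,k)$ and $\s$ be low. In $I(\alpha,e)+I(e,\alpha)$ every product
is $O(n^{|\s|+2}a_nS_n)$. All joins can be moved to the left with nonnegative
coefficients, and $\br{\alpha+Q_p,e}$ has a positive one. A mark of type $e$
only multiplies a count by $3n+O(1)$. Hence
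\begin{equation}\label{eq:crude}
a_n(\beta,\s)\lesssim n^{|\s|+1}a_nS_n
\end{equation}
for every $\beta=(p,k)$ with $k\le2Q_p$ and every low $\s$.

Apply Proposition~\ref{prop:four}, without spectators, to the orders
$(\beta,\beta,e,e)$ and $(\beta,e,\beta,e)$ with $\beta$ low, and subtract. By
\eqref{eq:crude}, $R'=O(n^3a_nS_n)$, and the errors from Lemma~\ref{lem:low} are
of the same order. After symmetrizing in the two pieces, a square appears:
\[
\sum_{\gamma,\gamma'}t_{\gamma\gamma'}(j+j')\sum_{n_1,n_2}a_{n_1}a_{n_2}\,
\E\bigl[Y_\gamma Y'_{\gamma'}(Y_\beta Y'_e-Y'_\beta Y_e)^2\bigr]
\lesssim n^3a_nS_n .
\]
Keep only $\gamma=\gamma'=\iota$, and use $Y_\iota\ge cn_1$ and
$Y'_\iota\ge cn_2$. This gives
\[
\sum\pi_n\min(n_1,n_2)\,\E(v_\beta-v'_\beta)^2\lesssim S_n ,
\]
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We shall attach to each type $\alpha$ a continuous function $\phi_\alpha$ on
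$\mathcal V$. For low types it is $v_\alpha$. Write
$\phi_\s=\prod_{\alpha\in\s}\phi_\alpha$, and call a list {\em regular} if
\[
\frac{a_n(\s)}{n^{|\s|}a_n}-\E_n\phi_\s\to0 .
\]
Low lists are regular. Define
\begin{gather*}
N^+_{L,\alpha}=\sum_{\gamma,\gamma'}t_{\gamma\gamma'}j'\,v_{\gamma'}
\sum_{m\le L}a_m(\alpha,\gamma),\qquad
N^-_{L,\alpha}=\sum_{\gamma,\gamma'}t_{\gamma\gamma'}j'\,v_{\gamma}
\sum_{m\le L}a_m(\alpha,\gamma'),\\
\Pi(g)=\sum_{n_1,n_2>L}\pi_n\,\E_{n_1}[\eta g],\qquad\text{where}\quad
\eta=\sum_{\gamma,\gamma'}t_{\gamma\gamma'}j'\,v_\gamma v_{\gamma'}\ge c .
\end{gather*}
Suppose the lists in the sum on the right of \eqref{eq:two} are regular. Then
this sum, divided by $n^{|\s|+2}a_n$, equals
\begin{equation}\label{eq:necks}
\E_n\bigl[\phi_\s(\phi_{\alpha'}N^+_{L,\alpha}+\phi_\alpha N^-_{L,\alpha'})\bigr]
+\Pi(\phi_\alpha\phi_{\alpha'}\phi_\s)+o_L(1)S_n .
\end{equation}
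Indeed, when $n_1\le L$ or $n_2\le L$, the terms with a spectator on the small
piece are negligible. When both exceed $L$, Lemma~\ref{lem:sos} lets us replace
$v'$ by $v$, and the sum over the placements of the spectators becomes
$(n_1+n_2)^{|\s|}$. Bounded shifts of the size are harmless by
Lemma~\ref{lem:ratio}.

\begin{lemma}\label{lem:S}
The sequence $S_n$ is bounded. There is a continuous function $\sigma$ on
$\mathcal V$ such that $\Pi(g)-\E_n[\sigma g]=o_L(1)$ for every continuous $g$.
\end{lemma}

\begin{proof}
Take marks $(\ell,\ell,\iota,\iota,\s)$ with $\s$ low. Choose the two active
marks in three ways, the others being spectators. By \eqref{eq:crude} the
remainders are smaller than $n^{|\s|+4}a_nS_n$ by a factor $O(1/n)$. The only
other terms with a high type are
\[
X=t_M\,a_{n-1}(\omega,\ell,\iota,\iota,\s),\qquad
X'=a_n(\iota+2,\iota,\ell,\ell,\s).
\]
They enter the left sides of $I(\ell,\ell)$, $I(\iota,\iota)$ and
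$I(\ell,\iota)$ as $MX$, $2X'$ and $(M+1)X-X'$ respectively. So they cancel in
\[
I(\ell,\iota)-\frac{M+1}{M}\,I(\ell,\ell)+\frac12\,I(\iota,\iota).
\]
By \eqref{eq:necks} this combination reads
\[
\Bigl(\frac12-\frac1M\Bigr)\Pi(v_\ell^2v_\iota^2\phi_\s)
=\E_n[p_L\phi_\s]+o_L(1)S_n ,
\]
where the polynomial $p_L(v)$ does not depend on $\s$.

Take $\s$ empty. The part of $S_n$ with $\min(n_1,n_2)\le L$ is bounded for
fixed $L$, and the rest is $O(\Pi(v_\ell^2v_\iota^2))$. So
$S_n\le C(L)+o_L(1)S_n$, and $S_n$ is bounded. By Fatou's lemma
$\sum m^2a_m<\infty$, so $p_L$ converges uniformly to some $p_\infty$. Put
$\sigma=p_\infty/\bigl((\frac12-\frac1M)v_\ell^2v_\iota^2\bigr)$. The claim
follows because the $\phi_\s$ span the polynomials.
\end{proof}

\begin{lemma}\label{lem:regular}
The functions $\phi_\alpha$ can be chosen so that all lists are regular.
\end{lemma}

\begin{proof}
Let $\beta=\alpha+Q_p$ be a high type over $p$, and consider
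$I(\alpha,e)+I(e,\alpha)$ with arbitrary spectators $\s$. In each product, the
high types on each piece have a smaller total degree than those of
$(\beta,\s)$. Induction on this total, with the argument that gave
\eqref{eq:crude}, shows that $a_n(\s)\lesssim n^{|\s|}a_n$ for all lists.

Consequently the remainder $R$ is always $O(n^{|\s|+1}a_n)$, and the numbers
\[
w_{p,q}=q\sum_m a_m\bigl((p,q)\bigr),\qquad N^\pm_\alpha=\lim_LN^\pm_{L,\alpha}
\]
are finite. In $\br{(p,q)\mid\alpha-q,\alpha'}$, the terms with $n_1>L$
contribute $O(n^{|\s|+2}a_n/L)$. So if $(\alpha-q,\alpha',\s)$ is regular,
\begin{equation}\label{eq:split}
\frac{q\,\br{(p,q)\mid\alpha-q,\alpha'}}{n^{|\s|+2}a_n}
=w_{p,q}\,\E_n[\phi_{\alpha-q}\phi_{\alpha'}\phi_\s]+o(1).
\end{equation}

Now give cost $0$ to the low types, cost $1$ to $(1,4)$, and cost $2k$ to every
other high type $(p,k)$. Apart from $R$, the same identity expresses
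$\br{\beta,e}$ through lists of smaller total cost than $(\beta,\s)$. By
induction on the cost, \eqref{eq:necks}, \eqref{eq:split} and
Lemma~\ref{lem:S}, we get
\[
\frac{\br{\beta,e}}{n^{|\s|+2}a_n}=3\,\E_n[\phi_\beta\phi_\s]+o(1),
\]
with a continuous function $\phi_\beta$ that does not depend on $\s$. Removing
the mark $e$ completes the induction.
\end{proof}

\subsection{The Limit Equations}

Fix $p$ and drop it from the notation. For a sequence $\psi(k)$, $k\ge1$,
extended by zero to $k\le0$, put $\psi(z)=\sum\psi(k)z^k$ and
\[
(\cL\psi)(k)=\sum_qt_q\psi(k+q)+\sum_qw_q\psi(k-q),\qquad
\Lambda(z)=\sum_{q\le Q}t_qz^{-q}+\sum_{q\ge1}w_qz^q .
\]
Thus $\cL$ multiplies generating functions by $\Lambda$. We have $t_Q>0$ and
$w_1>0$. For a given $v$, write $\phi(k)=\phi_{(p,k)}(v)$ and
$\phi^*(k)=k\phi(k)$, and similarly $N^\pm(k)$.

\begin{lemma}\label{lem:eqs}
Let $\nu$ be a subsequential limit of the law of $v$. For $\nu$-a.e.\ $v$ we
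have $\phi\ge0$ and $\sigma\ge0$, and there is $h>0$ such that for all three
values of $p$ and all $k\ge1$,
\begin{align}
h\phi(k)&=\cL\phi(k)+N^-(k),\label{eq:D}\\
(h+\sigma)\phi^*(k)&=\cL\phi^*(k)-kN^+(k),\label{eq:P}
\end{align}
and $\cL\phi^*(0)=6$.
\end{lemma}

\begin{proof}
Pass to the limit in \eqref{eq:two}. Low spectators multiply the integrand by
an arbitrary monomial, so $\nu$-a.e.
\[
\phi_{\alpha'}\Bigl(\frac1k\cL\phi^*(\alpha)-N^+_\alpha\Bigr)
-\phi_\alpha\bigl(\cL\phi(\alpha')+N^-_{\alpha'}\bigr)
=\sigma\phi_\alpha\phi_{\alpha'} .
\]
Define $h$ by \eqref{eq:D} at the type $e$. Taking $\alpha'=e$ gives
\eqref{eq:P}, and then $\alpha=e$ gives \eqref{eq:D}. The equation
$\cL\phi^*(0)=6$ counts the darts. Since $\Pi$ is a positive functional,
$\sigma\ge0$.

It remains to see that $\phi_\alpha\ge0$, which also gives $h>0$. For low $\s$,
the dessins in $a_n(\alpha,\s)$ with two marks close together are negligible.
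Indeed, replace a high edge by a vertex and delete the half-edges. Contract a
bounded tree spanning the vertices near each cluster of marks, triangulate the
faces of degree above $3$, and repair. This bounded-to-one operation turns each
cluster into a single marked vertex, so Lemma~\ref{lem:regular} gives the bound
$O(n^{|\s|}a_n)$.

The other dessins are counted as in Lemma~\ref{lem:low}. Hence for a polynomial
$g$, the integral $\int\phi_\alpha g\,d\nu$ is the limit of the sum of
$g(Y/n)/(na_n)$ over the dessins counted by $a_n(\alpha)$. This is nonnegative
if $g\ge0$ on $[0,C]^d$.
\end{proof}

Call such a $v$ a {\em solution}. Note that $N^\pm$ are linear in $v$, with
nonnegative coefficients.

\begin{lemma}\label{lem:root}
For a solution, $\sigma=0$. For each $p$, the equation $\Lambda(z)=h$ has a
smallest positive root $z_p$, and $0<\phi(k)\lesssim kz_p^{-k}$.
\end{lemma}

\begin{proof}
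By \eqref{eq:D} we have $h\phi\ge\cL\phi$, and in particular
$h\phi(k+1)\ge w_1\phi(k)$. So $\phi>0$, and $h^m\ge\cL^m(k,k)$ for all $m$. For
large $k$ the right side is the constant term of $\Lambda^m$. By Cram\'er's
theorem, applied to truncations of $\Lambda$, these constant terms grow at the
exponential rate $\inf_{z>0}\Lambda(z)$. So the root exists.

Consider the random walk which steps by $+q$ with probability $t_qz_p^{-q}/h$,
and by $-q$ with probability $w_qz_p^q/h$. As $z_p$ is the smallest root, the
mean step is nonnegative. By optional stopping, the walk started at $1$ reaches
$[k,k+Q)$ before $(-\infty,0]$ with probability at least $1/(k+Q)$. The function
$\phi(k)z_p^k$ is superharmonic for the killed walk, and the bound follows.

By \eqref{eq:P}, $(\Lambda(z)-h-\sigma)\phi^*(z)$ has nonnegative coefficients,
so $\Lambda(z)\ge h+\sigma$ on $(0,z_p)$. Letting $z\uparrow z_p$ gives
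$\sigma=0$.
\end{proof}

\begin{lemma}\label{lem:WH}
Fix a solution and $p$. Let $|\psi(k)|\lesssim k^Cz_p^{-k}$, and put
$r(k)=\cL\psi(k)-h\psi(k)$ for $k\ge0$.
\begin{enumerate}
\item If $r(k)=0$ for $k\ge1$ and $\psi(1)=0$, then $\psi=0$.
\item If $r\ge0$ and $r(0)>0$, then $\psi(z)\to+\infty$ as $z\uparrow z_p$.
\item If $r(k)\le0$ for $k\ge1$, and $\psi(z)$ is bounded below as
$z\uparrow z_p$, then $\psi\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $z_p=h=1$. The Wiener--Hopf factorization
\cite[\S XVIII.3]{Fel} of the walk above is
\[
1-\Lambda(z)=\bigl(1-U(1/z)\bigr)\bigl(1-D(z)\bigr).
\]
Here $U(y)=\sum_{i=1}^Qu_iy^i$ is the generating function of the strict
ascending ladder height, with $U(1)=1$. The series $D$ belongs to the weak
descending ladder height. It has nonnegative coefficients, $D(0)<1$ and
$D(1)\le1$.

Since $u_1>0$, the polynomial $A(y)=(1-U(y))/(1-y)$ has no zeros in the closed
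unit disc. So $1/A=\sum\kappa_iy^i$ with $\kappa_i$ decaying exponentially. The
partial sums of the $\kappa_i$ are the renewal probabilities of $U$, which are
bounded below by a positive constant. Hence $\sum_{i\le j}\kappa_iz^{-i}$ lies
in $[c,C]$, for all $j$ and all $z$ close to $1$.

Let $B(z)=(1/z-1)(1-D(z))\psi(z)$. This is a power series whose coefficients
grow at most polynomially, and $r$ is the part of $A(1/z)B(z)$ with nonnegative
powers. Inverting, $B_j=\sum_i\kappa_ir(j+i)$, so that
\begin{equation}\label{eq:B}
B(z)=\sum_{j\ge0}r(j)z^j\sum_{i\le j}\kappa_iz^{-i}.
\end{equation}
In case 1, $B$ is the constant $(1-D(0))\psi(1)=0$. In case 2, $B(z)\ge c$ near
$1$, while $0<1-D(z)\le1$.

In case 3, $\liminf_{z\uparrow1}B(z)\ge0$. By \eqref{eq:B} this forces
$\sum|r(j)|<\infty$, so $\sum B_j$ converges, to a nonnegative number. The
coefficients $g(k)=\sum_{j<k}B_j$ of $(1-D)\psi$ converge to this number. They
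satisfy $g(k)=\sum u_ig(k+i)-r(k)\ge\sum u_ig(k+i)$ for $k\ge1$. Iterating gives
$g\ge0$, and so $\psi=g/(1-D)$ has nonnegative coefficients.
\end{proof}

\begin{prop}\label{prop:unique}
There is only one solution.
\end{prop}

\begin{proof}
Let $v,\tilde v$ be solutions, and suppose first that $h<\tilde h$. Then
$\tilde z_p<z_p$, and $\Lambda-\tilde h$ has a simple zero at $\tilde z_p$ by
convexity. We have $\tilde N^\pm\lesssim N^\pm$. By \eqref{eq:D} and
\eqref{eq:P} for $v$, the generating functions of $\tilde N^\pm$ therefore
converge for $|z|<z_p$. The same equations for $\tilde v$ now show that
$\tilde\phi(z)$ and $\tilde\phi^*(z)$ are meromorphic near $\tilde z_p$, with at
most a simple pole. By part 2 of Lemma~\ref{lem:WH}, $\tilde\phi^*$ does have a
pole there. But $\tilde\phi^*=z\,d\tilde\phi/dz$, and a derivative cannot have a
simple pole. So $h=\tilde h$.

Suppose $v\ne\tilde v$. After exchanging them if necessary,
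$\theta=\min_\gamma v_\gamma/\tilde v_\gamma<1$. Let
$\psi=\phi-\theta\tilde\phi$, and note that $N^\pm-\theta\tilde N^\pm\ge0$. For
each $p$, part 2 applies to $k\psi(k)$, with $r(0)=6(1-\theta)$. So $\psi(z)$
is increasing near $z_p$, and part 3 gives $\psi\ge0$.

Now $h\psi\ge\cL\psi$, so $\psi(k)=0$ would imply $\psi(k+Q)=\psi(k-1)=0$, and
hence $\psi=0$. This contradicts $r(0)>0$. Thus $\psi$ is positive at every
type, contrary to the choice of $\theta$.
\end{proof}

From now on $\phi$, $N^\pm$, $h$ and $z_p$ are evaluated at this solution.

\begin{coro}\label{cor:points}
Under $\tau_n$ the vector $v$ converges in probability to the solution. For
every list, $a_n(\s)/(n^{|\s|}a_n)\to\phi_\s>0$. Moreover,
\begin{equation}\label{eq:tail}
\sum_{n_1,n_2>L}\pi_n=o_L(1).
\end{equation}
\end{coro}

\begin{proof}
Every $\nu$ is the point mass at the solution. For \eqref{eq:tail} use
Lemma~\ref{lem:S} with $g=1$, together with $\sigma=0$ and $\eta\ge c$.
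\end{proof}

This proves Theorem~\ref{thm:lln}.

\section{Locality}\label{sec:local}

In this section the spectators are either low or of type $\omega$.

\subsection{Distant Marks}

We first show that such marks do not affect what is seen from a typical point.

\begin{lemma}\label{lem:far}
Let $F$ be a local count, and let $\s$ contain $\ell$. The average of $F/n$ over
the dessins counted by $a_n(\s)$ equals $\E_n[F/n]+o(1)$.
\end{lemma}

\begin{proof}
We use induction on the number of marks of type $\omega$. If there are none,
apply Lemma~\ref{lem:low} and Corollary~\ref{cor:points}.

For the induction step consider $H$ with two leaves $x,x'$ and spectators $\s$.
Let
\[
\rho=(x-x')^2f'(x)f'(x')=-\chi(x,x')\,\chi(x',x).
\]
Give each cusp the value of $F$ on its limit dessin, or the sum of the two
values in the case of a split. We claim that
\begin{equation}\label{eq:claim}
\sum_{\text{cusps}}\mathrm{ord}(\rho)\,F/n=o(n^{|\s|+2}a_n).
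\end{equation}
Granting this, subtract $\E_n[F/n]$ times the identity
$\sum\mathrm{ord}(\rho)=0$, which is twice $I(\ell,\ell)$. By \eqref{eq:tail},
the only splits that matter have one piece of bounded size. The other piece
carries a leaf, a low mark and $\s$, so the induction hypothesis and
Lemma~\ref{lem:ratio} apply to it. They also apply to the joins
$\br{\ell+q,\ell}$ with $q<M$. The one remaining term is $\br{\omega,\ell}$,
and we obtain the lemma for the list $(\omega,\ell,\s)$.

To prove \eqref{eq:claim}, fix a graph $\Gamma\subset\C\setminus\{0,1\}$ which
cuts the sphere into three discs, each containing one of $0,1,\infty$. Its
preimage cuts $H$ into discs with one cusp each. At neighboring cusps the
permutations differ by boundedly many transpositions, so $F$ differs by $O(1)$.
Write each order as an integral of $d\log\rho$, and combine the two
contributions of each lifted edge of $\Gamma$. By the mean value inequality,
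the sum in \eqref{eq:claim} is at most
\[
\frac Cn\int|\partial_\xi\log\rho| .
\]
Here and below, integrals are over the part of the family lying above a fixed
small neighborhood of $\Gamma$, with respect to area in $\xi$.

We compute the derivative as in Rauch's variational formula \cite{Rau}. The
vector field $-\partial_\xi f/f'$ is holomorphic on the sphere except for a
simple pole at $b$, with residue $-1/f''(b)$. It gives the velocity of a leaf,
and minus its derivative is the rate of change of $\log f'$ at that leaf. Hence
\[
\partial_\xi\log\rho=-\frac{J(x,x')^2}{f''(b)},\qquad
\partial_\xi\log\lambda=\frac{J(x_1,x_2)J(x_3,x_4)}{f''(b)},
\]
where $J(x,x')=(x-b)^{-1}-(x'-b)^{-1}$, and
\[
\lambda=\frac{(x_1-x_3)(x_2-x_4)}{(x_1-x_4)(x_2-x_3)}
\]
is the cross-ratio of four leaves.

By Koebe's theorem, if a univalent map from a disc of radius $r$ omits $x$ and
$x'$, then it pulls back $d\log\frac{z-x}{z-x'}$ to a form of modulus at most
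$4/r$ at the center. Applied to the inverse of $\sqrt{f-\xi}$ near $b$, this
shows that $|\partial_\xi\log\rho|\le C$. Next, join $x_3$ to $x_4$ by $O(n)$
lifts of bounded paths which stay away from $0,1,\infty,\xi$, except for short
end segments at the two leaves. Applying Koebe's theorem to the inverse
branches of $f$ along this path gives $\bigl|\log|\lambda|\bigr|\le Cn$.

So $\int|\partial_\xi\log\lambda|^2$, which is the area covered by
$\log\lambda$, is at most $Cn$ times the degree of $\lambda$. By
Proposition~\ref{prop:four} and \eqref{eq:tail}, that degree is
$o(n^{|\s|+4}a_n)$.

Finally, consider the family with only the marks $\s$. Counting at the cusps
over $1$ shows that it has $O(n^{|\s|+1}a_n)$ sheets. On it let $G$ be the sum
of $|\partial_\xi\log\rho|$ over all pairs of unmarked leaves. By the two
formulas, $G^2$ is the sum of $|\partial_\xi\log\lambda|^2$ over quadruples, up
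to $O(n^3)$ from overlapping pairs. So $\int G^2=o(n^{|\s|+5}a_n)$. The
Cauchy--Schwarz inequality gives $\int G=o(n^{|\s|+3}a_n)$, which proves
\eqref{eq:claim}.
\end{proof}

\subsection{Holes}

Let $\kk=(k_1,\dots,k_m)$. A {\em hole} of shape $\kk$ is a marked face $x_0$ of
degree $m$ whose corners are, in cyclic order, distinct marked vertices
$u_1,\dots,u_m$ of degrees $k_1,\dots,k_m$. Let $Z_n(\kk;\s)$ be the weight of
dessins of size $n$ with such a hole and further marks $\s$.

Pull the $u_i$ together through the face, and put a pendant edge inside each of
the $m$ resulting loops. This makes one vertex of degree $K=m+\sum k_i$, and the
operation can be undone given one dart at that vertex. So
\begin{equation}\label{eq:holebound}
Z_n(\kk;\s)\le t_1^{-m}K\,a_{n+1}\bigl((0,K),\s\bigr).
\end{equation}

Fix a subsequence of $n$ along which all the ratios
\begin{equation}\label{eq:ratios}
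\frac{Z_{n+i}(\kk;\s)}{\phi_\s\,n^{|\s|+1}a_n},\qquad i\in\Z,
\end{equation}
converge. By \eqref{eq:holebound} and Corollary~\ref{cor:points}, the limits are
at most $t_1^{-m}K\phi_{(0,K)}$, uniformly in $i$ and $\s$. The multiplicities
in $\s$ range over $\N^{d+1}$. Fix a translation invariant mean on
$\Z\times\N^{d+1}$, and let $\mathcal C(\kk)$ be the mean of the limits over
$(i,\s)$. The purpose of the mean is that shifting the size, or adding a
spectator, leaves it unchanged. By Lemma~\ref{lem:root},
\begin{equation}\label{eq:growth}
\mathcal C(\kk)\lesssim k_1^2z_0^{-k_1}\qquad\text{for fixed }k_2,\dots,k_m .
\end{equation}

The next proposition is the heart of the proof. It says that the operator which
governs a single vertex also governs each corner of a hole.

\begin{prop}\label{prop:hole}
Let $\cL$ be the operator for $p=0$, acting on the variable $k_1$. Then
$\cL\mathcal C(\kk)-h\,\mathcal C(\kk)$ is a constant plus a finite linear
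combination of values $\mathcal C(\kk')$ with $\kk'$ shorter than $\kk$. The
constant and the coefficients do not depend on the subsequence.
\end{prop}

\begin{proof}
Consider $H$ with marks $x_0,u_1,\dots,u_m$, a leaf $x'$, and spectators $\s$.
Call {\em spokes} the $m$ lifts of the segment $[-\infty,0]$ that start at
$x_0$. They are well defined unless $b$ lies on one of them, and their
endpoints change only when $b$ crosses one. Let $\Omega\subset H$ be the set
where the spokes are well defined and end at $u_1,\dots,u_m$ in cyclic order.
On $\Omega$ they form a tree, the {\em star}, which avoids $x'$.

The set $\Omega$ is made of lifts of the upper and lower half-planes, glued
along some of their sides. Complete it to a compact surface with boundary. The
boundary consists of arcs, lying over $(-\infty,0)$, along which $b$ is on the
star. The arcs meet at {\em corners}, which lie at the cusps where $b$ collides
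with $x_0$ or with some $u_i$. All other cusps of $\Omega$ are interior.

Use the coordinate in which $u_1=0$, $x'=\infty$, $f=-z^{k_1}+\cdots$, and the
first spoke is tangent at $0$ to the positive axis. In this coordinate $b$ is a
holomorphic function on $\Omega$ with no zeros, and $b^{k_1}=-\chi(u_1,x')$.

There is a continuous branch of $\arg z$ along the star, starting from $0$ at
$u_1$. It gives a continuous branch of $\arg b$ on each boundary arc. If $b$
lies on two spokes, use the one with the smaller index. Define the {\em index}
of a corner as follows. Take the increment of $\arg b$ along a small
counterclockwise arc around the corner, subtract the difference between the
values of these branches at its end and at its start, and divide by $2\pi$. In
other words, the index is the winding number about $u_1$ of the path of $b$,
closed up along the star. By the argument principle,
\begin{equation}\label{eq:AP}
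\sum_{\text{interior cusps}}\mathrm{ord}(b)+\sum_{\text{corners}}\text{index}=0 .
\end{equation}

We divide \eqref{eq:AP} by $\phi_\ell\phi_\s n^{|\s|+2}a_n$, take the limit, and
then take the mean. In doing so, \eqref{eq:holebound} lets us estimate a hole
as if it were a single mark. Thus, as in Section~\ref{sec:deg}, we may neglect
the splits of spectators and the joins of $x'$ or a spectator with another
mark. In a product, \eqref{eq:tail} lets us keep only the terms in which one
piece has bounded size and carries no spectator. The sums over that size
converge absolutely, so they commute with the mean. There are six kinds of
terms.

\smallskip
(a) {\em Interior cusps.} The orders are those of Proposition~\ref{prop:two}.
The joins of $x'$ with unmarked vertices contribute
$-\sum_qt_q\phi_{\ell+q}\,\mathcal C(\kk)/\phi_\ell$. The splits that separate
$x'$ from the star, with $x'$ on the bounded piece, contribute
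$-N^-_\ell\,\mathcal C(\kk)/\phi_\ell$. By \eqref{eq:D} these add up to
$-h\,\mathcal C(\kk)$. The splits with the star on the bounded piece contribute
a constant.

\smallskip
(b) {\em The vertex $u_1$ joins an unmarked vertex of degree $q$.} The limit
has a hole of shape $(k_1+q,k_2,\dots,k_m)$. Of its $k_1+q$ sheets, $\Omega$
contains $k_1$ consecutive ones, which form one corner. In the model
$-z^{k_1}(1-z/y)^q$ we have $b=k_1y/(k_1+q)$, and $b$ is on the first spoke
exactly when $y>0$. So $\arg b$ runs from $0$ to $2\pi$, both branches are $0$,
and the index is $1$. The contribution is $t_q\,\mathcal C(k_1+q,k_2,\dots,k_m)$.

\smallskip
(c) {\em The vertex $u_1$ splits, with $x_0$ and $x'$ on the same side.} Let
the degrees be $k_1-q$ on this side and $q$ on the other. The $q(k_1-q)$ sheets
form $q$ corners. In the model $-z^{k_1}/(1-z/y)^q$ we have $b=k_1y/(k_1-q)$.
The first spoke goes to $\infty$, rather than to $y$, when $\arg y$ lies between
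$\pi q/k_1$ and $2\pi-\pi q/k_1$. The model is symmetric about the line through
$0$ and $y$, so a spoke from $0$ to $b$ does not cross that line. Hence the
branches at the start and at the end are $\pi q/k_1$ and $-\pi q/k_1$, and the
index is $1$. The contribution is $w_q\,\mathcal C(k_1-q,k_2,\dots,k_m)$.

\smallskip
(d) {\em Collisions at $x_0$ or at $u_i$, $i\ge2$, that involve nothing else of
interest.} These are the joins with an unmarked point or a spectator, and the
splits of $u_i$ with $x_0$ and $x'$ on the same side. The path of $b$ and its
closing path along the star stay in a shrinking disc which contains neither
$u_1$ nor $x'$. The index is $0$.

\smallskip
(e) {\em Some $u_i$ splits, with $x_0$ and $x'$ on different sides.} The
closed path stays in the neck, so its index is determined by the local model.
The piece containing the hole carries no other active mark, so only its bounded
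sizes matter. The other piece has a marked vertex, a leaf and $\s$. By
Corollary~\ref{cor:points} the contribution is a constant.

\smallskip
(f) {\em The face $x_0$ splits, or some $u_i$ and $u_j$ join.} In the first
case the limit is a pair of dessins, each with a shorter hole. In the second
case the marked face passes twice through one vertex. Separating the limit at
this vertex again gives a pair of dessins with shorter holes.

The number of corners is determined by the local model and the positions of the
spokes in it. The path of $b$ stays within the local model. The closing path
does too, except that in the second case it may run once around the Jordan
curve formed by spokes $i$ and $j$. Its winding number then depends only on the
sides of that curve on which $u_1$ and $x'$ lie. So the total index depends
only on the shapes of the two holes, on how they arise from $\kk$, and on which
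piece contains $x'$. In particular it does not depend on the interiors of the
pieces. Only bounded sizes of the piece without $x'$ matter. The contribution
is therefore a fixed finite linear combination of values $\mathcal C(\kk')$
with $\kk'$ shorter than $\kk$.

\smallskip
The terms (b) and (c) add up to $\cL\mathcal C(\kk)$, and the proposition
follows.
\end{proof}

\begin{coro}\label{cor:C}
The numbers $\mathcal C(\kk)$ do not depend on the subsequence.
\end{coro}

\begin{proof}
Use induction on the length of $\kk$. Fix $k_2,\dots,k_m$, and let $\psi(k_1)$
be the difference between the values for two subsequences. By
Proposition~\ref{prop:hole} and the induction hypothesis, $\cL\psi=h\psi$ for
$k_1\ge1$. In a dessin with at least three vertices, a face whose corners are
distinct cannot have a leaf as a corner. So $\psi(1)=0$. By \eqref{eq:growth},
part 1 of Lemma~\ref{lem:WH} applies.
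\end{proof}

\section{Existence of the Limit}\label{sec:limit}

The degrees are bounded, so every subsequence of $\tau_n$ has a further
subsequence which converges weakly.

\subsection{One Endedness}

Let $B_r$ be the union of the triangles incident with vertices at distance less
than $r$ from the root vertex. It is edge-connected and has bounded size. Hence
each component of its complement is bounded by a simple cycle of bounded
length.

\begin{lemma}\label{lem:end}
In every subsequential limit of $\tau_n$, a.s.\ the complement of each $B_r$
has exactly one infinite component.
\end{lemma}

\begin{proof}
Suppose two components have more than $L$ vertices each. Then there is a simple
cycle of bounded length $m$, near the root, with more than $L$ vertices on each
side. Cutting along it gives two dessins with holes, of boundedly many possible
shapes. By \eqref{eq:holebound}, the total weight of such rooted triangulations
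is at most a constant times
\[
\sum_{\substack{n_1+n_2=n+m\\ n_1,n_2>L}}n_1n_2\,a_{n_1}a_{n_2}
\lesssim\frac{na_nS_n}{L}.
\]
So their probability is $O(1/L)$, uniformly in $n$.
\end{proof}

\subsection{Taking the Limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tau$ be a subsequential limit. By Lemma~\ref{lem:end} it is a.s.\ one
ended. The union of $B_r$ with the finite components of its complement is a
rooted patch, and these patches exhaust the triangulation. So $\tau$ is
determined by the probabilities $\tau(P\subset T)$ that a given rooted patch
$P$ occurs at the root.

Let $P$ have boundary angles $j_1,\dots,j_m$ and $|P|$ internal vertices, and
let $t(P)$ be the product of the weights of these vertices. Let $F$ be the
number of darts at which $P$ occurs. This is a local count, and
$\E_n[F/n]\to6\,\tau(P\subset T)$ along the subsequence.

Removing a copy of $P$ leaves a hole, and conversely $P$ can be glued into a
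hole. Only $O(1)$ copies contain a mark. So the sum of $F$ over the dessins
counted by $a_n(\s)$ is
\[
t(P)\sum_{\kk}\Bigl(\prod_{i=1}^mt_{k_i+j_i-1}\Bigr)Z_{n-|P|}(\kk;\s)
+O(n^{|\s|}a_n),
\]
where the sum over $\kk$ is finite.

Pass to a further subsequence along which the ratios \eqref{eq:ratios}
converge. Apply the last formula at size $n+i$, and divide by
$\phi_\s n^{|\s|+1}a_n$. By Lemmas~\ref{lem:ratio} and~\ref{lem:far} and
Corollary~\ref{cor:points}, the limit is $6\,\tau(P\subset T)$ for every $i$ and
every $\s$ containing $\ell$. The lists without $\ell$ have mean zero. Taking
the mean,
\[
\tau(P\subset T)=\frac{t(P)}6\sum_{\kk}
\Bigl(\prod_{i=1}^mt_{k_i+j_i-1}\Bigr)\mathcal C(\kk).
\]
By Corollary~\ref{cor:C} the right side does not depend on the subsequence.
Hence all subsequential limits agree.
\end{proof}

\end{document}
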